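\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\se}{se}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep}

\title{Excluded minors and dim-boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A class of posets is dim-bounded if the dimension of its members is bounded by a function of the largest order of a standard example that they contain. Posets with planar cover graphs form such a class, and so do posets with cover graphs of bounded treewidth. Blake, Hodor, Micek, Seweryn, and Trotter conjectured a common generalization: for every $t$, the posets whose cover graphs have no $K_t$ minor form a dim-bounded class. We prove this conjecture. The conclusion extends to all subposets of such posets.
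\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All posets in this paper are finite. The \emph{dimension} $\dim(P)$ of a poset $P$, introduced by Dushnik and Miller~\cite{DM}, is the least number of linear orders whose intersection is the order of $P$. The simplest cause of large dimension is the \emph{standard example} $S_n$, where $n\ge2$. It has minimal elements $a_1,\dots,a_n$ and maximal elements $b_1,\dots,b_n$, with $a_i<b_j$ exactly when $i\ne j$, and its dimension is $n$. Let $\se(P)$ be the largest $n$ such that $S_n$ is a subposet of $P$, or $1$ if there is none. Then $\se(P)\le\dim(P)$, much as the clique number of a graph is at most its chromatic number. There is no converse in general: interval orders exclude $S_2$ and have unbounded dimension. A class of posets is \emph{dim-bounded} if some function $f$ satisfies $\dim(P)\le f(\se(P))$ throughout the class.

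The \emph{cover graph} of $P$ is its Hasse diagram, viewed as an undirected graph. If it is a forest, then $\dim(P)\le3$~\cite{TM}. Kelly~\cite{Kelly} constructed posets that contain arbitrarily large standard examples although their cover graphs are planar and have bounded treewidth. This raised the question whether standard examples are the only cause of large dimension when the cover graph is sparse.

Two answers are known. Joret, Micek, Pilipczuk, and Walczak~\cite{JMPW} proved dim-boundedness for cover graphs of bounded treewidth, and more generally for posets of bounded cliquewidth. Blake, Hodor, Micek, Seweryn, and Trotter~\cite{PD1} proved it for planar cover graphs, which settled a problem from the early 1980s. They proposed the following statement, which contains both of these results on cover graphs. It is listed as open in~\cite{PD2}.

\begin{conjecture*}[\cite{PD1}]
Excluding a fixed complete minor from the cover graph gives a dim-bounded class of posets.
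\end{conjecture*}

We prove the conjecture.

\begin{theorem}\label{thm:main}
For every positive integer $t$ there is a function $f_t$ such that $\dim(P)\le f_t(\se(P))$ for every poset $P$ whose cover graph has no $K_t$ minor.
\end{theorem}

Thus a minor-closed class of cover graphs gives a dim-bounded class of posets if and only if it is not the class of all graphs. The theorem does not extend to excluded topological minors~\cite[Section~6]{FMM}. We are not aware of an earlier proof even for toroidal or for $K_5$-minor-free cover graphs. Our functions $f_t$ grow quickly, and we make no attempt to estimate them. In contrast, the bound in~\cite{PD1} is polynomial, and linear bounds are known for posets with planar diagrams~\cite{PD2} and for posets with a planar cover graph and a least element~\cite{BMT}.

A related line of work bounds dimension in terms of height. Streib and Trotter~\cite{ST} did so for planar cover graphs, and Walczak~\cite{Walczak} for cover graphs with an excluded topological minor. There, every comparability is witnessed by a short path in the cover graph. In Theorem~\ref{thm:main} these paths may be arbitrarily long.

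We prove a slightly stronger statement about reachability in acyclic digraphs, Theorem~\ref{thm:technical}. It implies that Theorem~\ref{thm:main} also holds for all subposets of the posets in question (Corollary~\ref{cor:sub}).

\section{Outline of the proof}

The proof uses two substantial external results: the planar theorem of~\cite{PD1}, and the graph minor structure theorem of Robertson and Seymour~\cite{RS} in the form given in~\cite{DKMW}. We view a poset as an acyclic digraph, and we color incomparable pairs so that no alternating cycle is monochromatic.

Most steps use induction on the order of a largest standard example. If $a\not\le b$, then the pairs $(\alpha,\beta)$ with $a\le\beta$ and $\alpha\le b$ span only smaller standard examples, so they have bounded dimension. Hence a set of pairs of \emph{large} dimension behaves like a single element: whatever lies below all its upper ends lies below whatever lies above all its lower ends. Section~\ref{sec:coloring} gives two coloring lemmas that go with this principle, one for structures arranged along a line and one for structures arranged along a tree.

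The tree lemma reduces Theorem~\ref{thm:main} to a single almost embeddable torso, in which each attached branch is replaced by one source and one sink. Apex vertices are easily removed. Three obstacles remain.

First, the source and the sink of a branch may both be adjacent to all three vertices of a facial triangle. We call this a \emph{double}. Doubles destroy planarity, and their number is unbounded. In Section~\ref{sec:doubles} we extend the planar theorem to plane digraphs with doubles.

Second, there are vortices. In Section~\ref{sec:vortex} we treat one vortex on the sphere. We unfold the plane part alone, ignoring the vortex. This produces nested cuts whose orientations alternate, so a directed path can cross two consecutive cuts only through a bounded set of vortex vertices. The tree lemma then leaves a bounded number of layers, which the line lemma handles.

Third, there is the surface. In Section~\ref{sec:surfaces} we show that a set of pairs of very large dimension contains two sets of large dimension that live in disjoint subgraphs. One of the two subgraphs is topologically simpler than the whole.

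Several ideas are borrowed. Unfolding is due to Streib and Trotter~\cite{ST}. Lemma~\ref{lem:nest} abstracts the shadows and addresses of~\cite{BMT,PD1}, and the potential in Lemma~\ref{lem:faces} is modelled on the treatment of In-Out cycles in~\cite{PD1}. The induction in the tree lemma is an elementary substitute for Colcombet's factorization theorem~\cite{Colcombet}, which is used in~\cite{JMPW}. Cutting a line into blocks of large chromatic number is a standard device, see~\cite{McG}. Separators made of directed paths go back to Thorup~\cite{Thorup}.

\section{Preliminaries}

\subsection{Relations}
A \emph{relation} consists of disjoint finite sets $A$ and $B$ of \emph{terminals} and a set $R\subseteq A\times B$ of \emph{links}. We write $a\le b$ when $(a,b)$ is a link. The other elements of $A\times B$ are \emph{pairs}. The letters $a,\alpha$ always denote terminals in $A$, and $b,\beta$ terminals in $B$. When a set $I$ of pairs is discussed, only the terminals that occur in $I$ are considered.

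An \emph{alternating cycle} is a cyclic sequence of $k\ge2$ pairs $(a_i,b_i)$ with $a_i\le b_{i+1}$ for all $i$. It is \emph{strict} if there are no other links $a_i\le b_j$. A shortest alternating cycle in a set of pairs is strict. Let $\dim(I)$ be the least number of colors in a coloring of $I$ without a monochromatic alternating cycle. For the incomparable pairs of a poset that is not a chain, this is the dimension of the poset~\cite{TM}. Let $\se(I)$ be the largest $k$ for which there are terminals $a_1,\dots,a_k,b_1,\dots,b_k$ of $I$ with $a_i\le b_j$ exactly when $i\ne j$. The pairs $(a_i,b_i)$ need not belong to $I$.

Throughout, $s$ is an upper bound on $\se(I)$, and \emph{bounded} means bounded in terms of $s$ and the parameters of the current statement. Dimension is subadditive, so we may split $I$ into a bounded number of sets and treat each separately. The words ``we may assume'' often refer to such a split. Also, if $I$ is partitioned so that every alternating cycle lies in one part, then $\dim(I)$ is the largest dimension of a part.

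For terminals $a\not\le b$ of $I$, let
\[N(a,b)=\{(\alpha,\beta)\in I: a\le\beta\text{ and }\alpha\le b\}.\]
Then $\se(N(a,b))<\se(I)$, as is also noted in~\cite{HMT}. In every proof by induction on $s$, we write $c_0$ for the bound obtained for $s-1$. Thus
\begin{equation}\label{eq:N}
\dim N(a,b)\le c_0\quad\text{whenever }a\not\le b.
\end{equation}

\subsection{Networks}
A \emph{network} is an acyclic digraph with a set $A$ of sources and a disjoint set $B$ of sinks. We write $u\le v$, and say that $u$ \emph{reaches} $v$, if there is a directed path from $u$ to $v$. This defines a relation. Put $\up u=\{v:u\le v\}$ and $\dn v=\{u:u\le v\}$. A \emph{witnessing path of $I$} is a directed path from a terminal $a$ of $I$ to a terminal $b$ of $I$. A class of networks is \emph{good} if $\dim(I)$ is bounded by a function of $\se(I)$ for all sets $I$ of pairs in its members. Reversing all edges and exchanging $A$ and $B$ preserves both parameters.

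\begin{proposition}\label{prop:basic}
Let $I$ be a set of pairs in a network.
\begin{enumerate}
\item\label{b:parts} If the terminals are partitioned so that no link joins different parts, then the pairs that join different parts have dimension at most $2$.
\item\label{b:avoid} For every set $X$ of vertices, $I$ splits into $2^{|X|}$ sets whose witnessing paths avoid $X$.
\item\label{b:exchange} If witnessing paths for $a\le b$ and $a'\le b'$ meet a common directed path, then $a\le b'$ or $a'\le b$ through that path.
\item\label{b:two} If every witnessing path of $I$ meets one of two given directed paths, then $\dim(I)\le\se(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For~\ref{b:parts}, order the parts and split the pairs according to which terminal comes first. For~\ref{b:avoid}, split according to $\up a\cap X$. Item~\ref{b:exchange} is clear. In~\ref{b:two}, a strict cycle has at most one link through each path, by~\ref{b:exchange}. Put $(a,b)\prec(a',b')$ if $a\le b'$ through the first path and $a'\le b$ through the second. By~\ref{b:exchange}, this is a strict partial order. Its chains have size at most $\se(I)$, and its antichains contain no alternating cycles.
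\end{proof}

The following is the main technical theorem of~\cite[Section~9]{PD1}, applied to the reachability order of a network.

\begin{theorem}[\cite{PD1}]\label{thm:planar}
If $I$ is a set of pairs in a network with a planar underlying graph and $s=\se(I)$, then $\dim(I)\le64s^6(s+3)^2+12$.
\end{theorem}

\subsection{Drawings and vortices}
A \emph{double} consists of a source $m^-$ and a sink $m^+$, called \emph{twins}, with the same three neighbors, none of which belongs to a double. A \emph{drawing} of a digraph on a surface is an embedding in which some doubles are each represented by one vertex of degree three. From now on the word double refers only to these. If a neighbor is deleted, the twins can be drawn apart, so subgraphs inherit drawings. A \emph{plane network} is a network with a drawing in the plane. A set of pairs in it is \emph{plain} if no two of its terminals are twins. Plain sets have bounded dimension by Theorem~\ref{thm:planar}, since a twin that is not a terminal can be deleted.

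Two disjoint paths cannot both pass through a double, since they would share one of its neighbors. So disjoint paths do not cross. We may \emph{pad} a double: for each two of its neighbors, draw beside it a new source and a new sink adjacent to these two. This does not change the relation, and any path through a twin can be rerouted through the padding. We pad doubles whenever it is useful. A \emph{connector} between two vertices is a new path of length at most four whose edges alternate in direction and which has at least one inner vertex. Connectors add no comparabilities between old vertices, and they can be oriented so that terminals remain sources and sinks.

Let $\cN(g,h,k)$ be the class of networks that are the union of a digraph $D_0$, drawn on a surface of Euler genus at most $g$, and at most $h$ disjoint digraphs called \emph{vortices}, as follows. The vortices are assigned disjoint closed discs. The disc of a vortex meets $D_0$ exactly in the vertices shared by $D_0$ and the vortex. These lie on its boundary and do not belong to doubles. Each vortex has a path decomposition whose bags have size at most $k$ and are indexed, in order, by points of this boundary. Each shared vertex lies in the bag at its own point.

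\subsection{Unfolding}
Let $r$ be a source of a connected acyclic digraph. Its \emph{unfolding} from $r$ is the partition into layers $Z_0=\{r\},Z_1,\dots$, where $Z_i$ consists of the vertices in no earlier layer that are reachable from $Z_{i-1}$, if $i$ is odd, or that reach $Z_{i-1}$, if $i$ is even. An edge between different layers goes from an even layer to an adjacent odd one. The set $Z_{<i}$ is connected. If the doubles are padded, the paths that put a vertex into its layer need not pass through twins. So in a drawing we can contract $Z_{<i}$ to one vertex, after deleting the twins in it, and the later layers are unaffected.

\begin{lemma}[\cite{ST}; see {\cite[Subsection~3.6]{PD1}}]\label{lem:root}
Let $I$ be a set of pairs in a network drawn on a surface. There is $I'\subseteq I$ with $\dim(I)\le2\dim(I')+4$ such that, up to reversal, the relation on the terminals of $I'$ is realized by a network drawn on the same surface in which some source reaches every terminal $b$ of $I'$.
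\end{lemma}
\begin{proof}
Pass to a component by Proposition~\ref{prop:basic}\ref{b:parts}, and unfold it. The cited result gives a subset with at least half the dimension and an index $i$ such that all its terminals lie in $Z_{\ge i}$, and $Z_i$ contains all its terminals $b$ if $i$ is odd, and all its terminals $a$ if $i$ is even. If $i=0$, take $I'=\emptyset$. Otherwise contract $Z_{<i}$.
\end{proof}

\section{Two coloring lemmas}\label{sec:coloring}

\subsection{Relations along a line}
Suppose that every terminal has an integer position $\pi$. A link \emph{crosses} the integers that lie strictly between the positions of its ends. For $\pi(a)<l$, let $B_l(a)=\{b:\pi(b)>l,\ a\le b\}$.

\begin{lemma}[Line lemma]\label{lem:line}
The dimension of $I$ is bounded in terms of $c$ if the following hold for both $\pi$ and $-\pi$.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item\label{L1} The pairs within any $15$ consecutive positions have dimension at most $c$.
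\item\label{L2} If links $a\le b$ and $a'\le b'$ cross a common integer, then $a\le b'$ or $a'\le b$.
\item\label{L3} Let $a'\le b$, where $\pi(b)=j$ and $|\pi(a')-j|\le1$. Suppose that some link to $b$ crosses $j-3$ and some link from $a'$ crosses $j+3$. Let $\pi(a)<j-3$ and $b^*\in B_{j+3}(a)$, with $a\not\le b$ and $a'\not\le b^*$. Then there are at most $c$ different sets $B_{j+3}(\alpha)$ with $\pi(\alpha)<j-3$ and $\alpha\not\le b^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\ref{L2}, no two links of a strict cycle cross a common integer. Split the pairs with $|\pi(a)-\pi(b)|\le7$ according to $\pi(b)\bmod16$. In each class, $\pi(b)$ is then constant on every strict cycle, so these pairs have dimension at most $16c$.

By symmetry we may assume that $\pi(b)\ge\pi(a)+8$ for all pairs, and that all values $\pi(b)$ lie in one residue class modulo $8$. Call its members \emph{junctions}. Consider a strict cycle $(a_1,b_1),\dots,(a_k,b_k)$ with $\pi(a_1)$ minimum. Suppose that $i\ne1$ and $\pi(b_i)\le\pi(b_2)$. If the link $a_i\le b_{i+1}$ crossed any integer, it would cross one that is also crossed by $a_1\le b_2$. Hence $|\pi(a_i)-\pi(b_{i+1})|\le1$, and so $\pi(b_{i+1})<\pi(b_i)$. By induction this holds for $i=2,\dots,k$. Thus $p=(a,b)=(a_1,b_1)$, $p'=(a',b')=(a_k,b_k)$, and $b^*=b_2$ satisfy
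\[
a'\le b,\quad|\pi(a')-\pi(b)|\le1,\quad\pi(b^*)\ge\pi(b')>\pi(b),\quad a\le b^*,\quad a'\not\le b^*.
\]
Call such $(p,p')$ a \emph{conflict}. It suffices to give different colors to the members of each conflict. Because of the link $a_1\le b_2$, we may also assume that every $a$ has a link going at least $8$ positions to the right, and every $b$ has a link coming from at least $8$ positions to the left. So~\ref{L3} applies to every conflict.

For fixed $l$, the sets $B_l(\alpha)$ form a chain under inclusion by~\ref{L2}. Order $A$ by position, breaking ties arbitrarily. Say that $\alpha$ is \emph{alive} at $l>\pi(\alpha)$ if no earlier terminal has the same set $B_l$. These times $l$ form an interval, which starts at $\pi(\alpha)+1$ if it is nonempty. Two terminals keep their order under inclusion while both are alive. At a junction $j$, a terminal \emph{passes} if it is alive at both $j-3$ and $j+3$, \emph{dies} if it is alive only at the former, and \emph{is born} if it is alive only at the latter. It is \emph{low} at $j$ if at most $c$ passing terminals have a strictly smaller set $B_{j+3}$. At most $c+1$ terminals both pass and are low at $j$.

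Let $H_1$ be the graph on $A$ in which, for each junction $j$, each low passing terminal is adjacent to the other low passing terminals and to all terminals that are born or die at $j$. A set $S\subseteq A$ spans at most $2(c+1)|S|$ edges of the second kind. To count edges of the first kind, sweep the junctions and keep the list of the $c+1$ lowest passing members of $S$. Each terminal starts and stops passing at most once, so there are at most $2|S|$ arrivals in the list. Each creates at most $c$ edges. Thus $H_1$ has bounded degeneracy and bounded chromatic number.

Let $H_2$ be the graph on the junctions in which $ij$ is an edge if some terminal is born at $i$, dies at $j$, and is low at both. Fix one such terminal for each edge. Suppose that edges $ij$ and $i'j'$, with terminals $\alpha$ and $\alpha'$, satisfy $i<i'<j<j'$. If $\alpha$ is the lower of the two, then it is one of at most $c$ terminals that pass below $\alpha'$ at $i'$. Otherwise $\alpha'$ is one of at most $c+1$ terminals that pass $j$ and whose sets $B_{j+3}$ are contained in $B_{j+3}(\alpha)$. So the graph of crossings between edges of $H_2$ has an orientation of bounded outdegree. Hence $H_2$ is a union of boundedly many outerplanar graphs, and it has bounded chromatic number.

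For a pair $p=(a,b)$ with $j=\pi(b)$, let $\tau(p)$ be the terminal alive at $j-3$ with the same set $B_{j-3}$ as $a$. Color $p$ by the color of $\tau(p)$ in $H_1$, the color of $j$ in $H_2$, and whether $\tau(p)$ both dies and is low at $j$.

Consider a conflict $(p,p')$, with junctions $j<j'$. We have $B_{j+3}(a')\subsetneq B_{j+3}(a)$. Apply~\ref{L3} to a member of $B_{j+3}(a)$ that lies in no smaller set of the chain. This shows that $\tau(p)$ is low at $j$. The terminal $\tau(p')$ has position at most $j+1$ and is alive at $j'-3$, so it is alive at $j+3$. It is not linked to $b^*$, so it differs from $\tau(p)$ and is low at $j$ as well. If $p$ and $p'$ have the same color, then $\tau(p)$ and $\tau(p')$ are nonadjacent in $H_1$. So $\tau(p)$ dies at $j$ and $\tau(p')$ is born at $j$. Then $\tau(p')$ dies and is low at $j'$, so $jj'$ is an edge of $H_2$, a contradiction.
\end{proof}

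We will obtain positions as follows. Suppose that the terminals are divided into a sequence of cells, so that the pairs inside any one cell, and the pairs separated by any one gap, have bounded dimension. Given a threshold $\theta$, group the cells from left to right into \emph{blocks}, closing a block as soon as the pairs inside it have dimension greater than $\theta$. Let $\pi$ be the index of the block. Then~\ref{L1} holds with a bounded $c$, and the pairs inside any block crossed by a link have dimension greater than $\theta$.

\subsection{Relations along a tree}
Now suppose that the terminals are placed at the nodes of a rooted tree $T$. Let $T_y$ be the subtree rooted at $y$, and let $A_y,B_y,I_y$ be the terminals and pairs inside it. Two terminals, both in $A$ or both in $B$, are \emph{alike outside $T_y$} if they have the same links to the terminals outside $T_y$.

Let $X$ be a connected set of nodes with top node $x$. Its \emph{branches} are the subtrees $T_y$ such that $y\notin X$ and the parent of $y$ is in $X$. Let $R_X^+$ be obtained from $R$ by adding all possible links inside each branch, and $R_X^-$ by removing all links inside each branch. The \emph{weight} of $X$ is the larger of two numbers: the dimension in $R_X^+$ of the pairs of $I_x$ that lie inside no branch, and the dimension in $R_X^-$ of the pairs that lie inside a branch.

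\begin{proposition}\label{prop:se}
The first of these two sets of pairs has $\se$ at most $4s$ in $R_X^+$. Let $Y$ be a subset of the second, and let $R_X^-\subseteq R'\subseteq R$ on its terminals. If any two terminals $a$ of $Y$ in the same branch have the same links in $R'$, then $Y$ has $\se$ at most $s$ in $R'$.
\end{proposition}
\begin{proof}
Let $(a_i,b_i)$ witness the value of $\se$. In the first case, color the branches red and blue at random, and discard $i$ if $a_i$ is in a blue branch or $b_i$ is in a red one. Each index survives with probability at least $1/4$, and the survivors use no added link. In the second case, whenever $a_i$ and $b_i$ lie in the same branch, replace $a_i$ by a terminal $a$ with $(a,b_i)\in Y$. The result is a witness in $R$.
\end{proof}

\begin{lemma}[Tree lemma]\label{lem:tree}
The dimension of $I$ is bounded in terms of $s,q,c$ if every node has weight at most $c$, and for every node $y$ with parent $x$,
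\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} $A_y$ splits into at most $q$ classes of terminals alike outside $T_y$, and
\item\label{T2} $B_y$ splits into at most $q$ classes of terminals alike outside $T_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
First we show that, with $y$ ranging over the children of a node $x$,
\begin{equation}\label{eq:star}
\dim(I_x)\le c+qc\max_y\dim(I_y).
\end{equation}
The pairs inside no branch need $c$ colors. Color a pair $(a,b)\in I_y$ by the class of $a$ in~\ref{T1}, its color in $I_y$, and its color in $R_{\{x\}}^-$. A monochromatic strict cycle does not lie in one branch, so some link leaves each branch that it visits. All its terminals $a$ in that branch are linked to the end of this link, so there is only one of them. Hence the cycle is a cycle in $R_{\{x\}}^-$, a contradiction.

An \emph{$(n,d)$-typing} consists of an equivalence $\sim_y$ on $A_y\cup B_y$ with at most $n$ classes for each node $y$, with two properties. Terminals equivalent at $y$ are equivalent at its parent. Two terminals equivalent at $y$, both in $A$ or both in $B$, are alike outside the subtree of the $d$th ancestor of $y$, if that ancestor exists. Conditions~\ref{T1} and~\ref{T2} give a $(2q,1)$-typing. We prove by induction on $n$, for all $d$, that the lemma holds with~\ref{T2} replaced by the existence of an $(n,d)$-typing.

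\smallskip\noindent\emph{The case $n=1$.}
We use induction on $s$. Call $y$ \emph{large} if $\dim(I_y)>c_0$. We may assume that the root is large. For a pair $p$, let $h(p)$ be the greatest depth of a large node $y$ with $p\in I_y$. The \emph{depth} of a link is the depth of the lowest common ancestor of its ends.

We claim that in a strict cycle, both links at $p=(a_i,b_i)$ have depth at least $h(p)-2d$. By symmetry, suppose that $a_{i-1}\le b_i$ has depth $e<h(p)-2d$. Let $y'$ and $y$ be the nodes of depths $e+d+1$ and $e+2d+1$ whose subtrees contain $p$. Then $a_{i-1}$ is linked to all of $B_{y'}$, so $b_{i+1}$ is outside $T_{y'}$. Hence all of $A_y$ is linked to $b_{i+1}$. Thus $I_y\subseteq N(a_{i-1},b_{i+1})$, which contradicts~\eqref{eq:N}, as $y$ is large.

Let $R^h$ be obtained from $R$ by adding all links inside $T_y$ for each large $y$ of depth $h+1$. For each node $x$ of depth $\max(0,h-2d)$, the pairs $p\in I_x$ with $h(p)=h$ have bounded dimension in $R^h$. Indeed, inside the subtree of a node of depth $h+1$ they have dimension at most $c_0$, and we can apply~\eqref{eq:star} in $R^h$ at most $2d+1$ times. Color each pair $p$ by its color in this coloring and by $h(p)\bmod(2d+1)$.

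Consider a monochromatic strict cycle, and let $h$ be the least value of $h(p)$ on it. By the claim, the cycle lies in one subtree of depth $\max(0,h-2d)$. Both links at a pair with $h(p)>h$ have depth at least $h+1$. So each run of such pairs, together with the adjacent links, lies in the subtree of one large node of depth $h+1$. Hence the pairs with $h(p)=h$ form a cycle in $R^h$. It has length at least two, since they are pairs in $R^h$. This is a contradiction.

\smallskip\noindent\emph{The case $n>1$.}
Partition $T$ from the root downwards into connected parts. The part $X$ with top node $x$ consists of $x$ and all its descendants $y$ such that $A_y\cup B_y$ meets $n$ classes of $\sim_x$. For $y\in X$, the equivalence $\sim_y$ is the restriction of $\sim_x$.

We claim that $X$ has bounded weight. Move the terminals of each branch to the adjacent node of $X$, and consider $R_X^+$ or $R_X^-$ on the tree $X$, with the corresponding set of pairs. Links between $T_y$ and its complement are unchanged for $y\in X$, so~\ref{T1} persists. Each set of pairs in the definition of the new weight of a node $y$ is contained in one of the two old sets for $y$, and it carries the same relation $R_{\{y\}}^\pm$. So the weights are still at most $c$. Split the pairs by the $\sim_x$-classes of their terminals, and for $R_X^-$ also by the class of $a$ in its branch under~\ref{T1}. Each set has a $(1,d)$-typing, and it has bounded $\se$ by Proposition~\ref{prop:se}. The case $n=1$ proves the claim.

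Now contract every part to a node. Give the root part the trivial equivalence. Give any other part the restriction of $\sim_x$, where $x$ is the top node of its parent part. This is an $(n-1,d+1)$-typing, and induction applies.
\end{proof}

\section{Plane networks with doubles}\label{sec:doubles}

This section proves the following extension of Theorem~\ref{thm:planar}.

\begin{proposition}\label{prop:doubles}
The class of plane networks is good.
\end{proposition}

\subsection{Nested regions}
Suppose that each terminal $b$ has a sequence of sets $F_0(b),F_1(b),\dots$, and that for each $(a,b)\in I$ some $F_j(b)$ does not contain $a$. The least such $j$ is the \emph{level} of the pair, and $(F_0(b),\dots,F_{j-1}(b))$ is its \emph{address}.

\begin{lemma}\label{lem:nest}
For each address $\sigma$, let $\preceq_\sigma$ be a relation that extends $\le$ on the terminals $b$ whose sequence begins with $\sigma$. Suppose that the pairs with address $\sigma$ are pairs of $\preceq_\sigma$ and have dimension at most $c$ in it. Suppose also that whenever $(a,b)\in I$, $a\le b'$, and the sequences of $b$ and $b'$ have a common beginning $\sigma$ of length $i$,
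\begin{enumerate}[label=\textup{(N\arabic*)}]
\item\label{N1} if the level of $(a,b)$ exceeds $i$, then $F_i(b')\subseteq F_i(b)$, and
\item\label{N2} if it exceeds $i+1$ and $\sigma$ is an address, then $\alpha\preceq_\sigma b$ implies $\alpha\preceq_\sigma b'$.
\end{enumerate}
Then $\dim(I)\le2c$.
\end{lemma}
\begin{proof}
Color each pair by the parity of its level and by its color at its address. Let $j$ be the least level on a monochromatic cycle. Applying~\ref{N1} around the cycle for $i=0,\dots,j-1$, we see that all its terminals $b$ have the same beginning $\sigma$ of length $j$. By~\ref{N2}, the pairs of level at least $j+2$ can be skipped in $\preceq_\sigma$. This leaves a monochromatic cycle, or a single pair that is a link, in $\preceq_\sigma$. Both are impossible.
\end{proof}

\subsection{Sources in faces}
For vertices $x\le v$, let $[x,v]$ be the union of all directed paths from $x$ to $v$. In the plane, let $F_x(v)$ be the union of $[x,v]$ and its bounded faces.

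In this subsection, $U$ is an acyclic digraph embedded in the plane, without doubles, whose only source $x$ lies on the unbounded face. For vertices of $U$, write $z\preceq v$ if $z\in F_x(v)$. In that case $F_x(z)\subseteq F_x(v)$, since a directed path from $x$ to $z$ lies in $[x,v]$ up to some vertex and in a bounded face of $[x,v]$ afterwards. So $\preceq$ is transitive.

A \emph{point} is a place in a corner, that is, in an angle between consecutive edges at a vertex. A corner may contain several points. We apply $\preceq$ to points via their vertices. A vertex $v$, or a point at $v$, \emph{hides} a point if the face of that point lies in $F_x(v)$.

Fix a spanning tree of $U$ directed away from $x$. Walking around it, starting at $x$ in the unbounded face, orders all points linearly; we write $<$ for this order. The points of two different faces do not interleave. The points between the two ends of a non-tree edge are exactly those inside its fundamental cycle, and we say that the edge \emph{spans} them. So $v$ hides a point if and only if an edge of $[x,v]$ spans it. In particular, if $v$ hides a point of a face, then it hides everything from the first to the last point of that face.

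\begin{proposition}\label{prop:between}
Let a point $q$ lie between points $p$ and $p'$, and suppose that $p'$ does not hide $q$.
\begin{enumerate}
\item\label{i:meet} Every directed path from $p$ to $p'$ meets the tree path from $x$ to $q$.
\item\label{i:hide} If $p'$ hides $p$, then $q$ hides $p$.
\item\label{i:prec} If $p\preceq p'$, then $p\preceq q$.
\end{enumerate}
\end{proposition}
\begin{proof}
A vertex off the tree path to $q$ has all its points on one side of $q$. So a path violating~\ref{i:meet} has an edge that spans $q$, and $p'$ hides $q$. In~\ref{i:hide}, some edge leading to $p'$ spans $p$ but not $q$, and by~\ref{i:meet} its head reaches $q$. Item~\ref{i:prec} follows from the first two.
\end{proof}

Consider a relation in which every terminal $b$ is a vertex of $U$, every terminal $a$ has a set of points called its \emph{entries}, and $a$ is linked to $b$ when $z\preceq b$ for some entry $z$ of $a$.

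\begin{lemma}\label{lem:faces}
Let a set $I$ of pairs in this relation be divided into groups. Suppose that the entries of each group lie in one face, and that the entries of different groups are distinct and do not interleave. If every group has dimension at most $c$, then $\dim(I)\le146c$.
\end{lemma}
\begin{proof}
We may assume that $c=1$. Order the pairs of each group so that all links go forward. Give each pair its own copy of its terminal $a$, and add to it the entries of all later pairs of its group. The pairs remain pairs. The entry sets in a group are now nested, so the pairs of a strict cycle lie in different groups.

For a pair $u$, let $G_u$ be the set of entries of its group, and let $b_u$ be a fixed point at its terminal $b$. Note that $b_u$ hides no entry of $u$. Call an entry of $u$ \emph{free} if it does not hide $b_u$. Consider a strict cycle with points $b_1,\dots,b_k$ and entries $z_i\preceq b_{i+1}$. Strictness gives $b_i\not\preceq b_j$ for $i\ne j$. So no $b_j$ hides another $b_i$, and each $z_i$ is free. By Proposition~\ref{prop:between}, no other $b_j$ lies between $z_i$ and $b_{i+1}$. Hence the pairs with no free entry after $b_u$ contain no cycle, and neither do those with no free entry before $b_u$.

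Spending two colors, we may assume that every pair has free entries on both sides of $b_u$. Let $r_u$ be the last one. Now whatever hides a point of $G_u$ hides all of $G_u$ and $b_u$. Say that $u$ is \emph{inside} $v$ if $G_u$ lies between two consecutive points of $G_v$. Write $p\lhd p'$ if $p<p'$ and neither hides the other. This relation is transitive by Proposition~\ref{prop:between}\ref{i:hide}.

Call $(u,v)$ a \emph{left conflict} if $u$ is inside $v$ and there are a point $\tau$, an entry $\ell<G_u$ of $v$, and a free entry $z>b_u$ of $u$ such that
\[
b_u\lhd\tau\unlhd b_v,\qquad\ell\preceq b_u,\qquad z\preceq\tau,\qquad\ell\not\preceq\tau.
\]
\emph{Right conflicts} are defined with the order reversed.

\begin{claim}
Every strict cycle contains a left or a right conflict.
\end{claim}
\begin{proof}
No $z_j$ with $j\ne i$ lies between $z_i$ and $b_{i+1}$. Otherwise, as $b_{i+1}$ does not hide it, we would get $z_i\preceq z_j\preceq b_{j+1}$. So the intervals with ends $z_i$ and $b_{i+1}$ are pairwise disjoint.

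We show that for some $i$, the point $b_{i+2}$ equals $b_i$ or lies between $b_{i+1}$ and $b_i$. Suppose not, and let $b_1$ be the first of these points. Then $b_1<b_k<b_2<b_3$. So $b_1<b_{j+1}<b_2<b_j$ for some $j$, and hence $b_1<z_j<z_1<b_j$. The first pair has an entry before $b_1$ and the $j$th has an entry after $b_j$. So their groups interleave, a contradiction.

By symmetry, let $b_{i+1}<b_{i+2}\le b_i$ in the order of points. Let $v$ and $u$ be the $i$th and $(i+1)$st pairs, and put $\ell=z_i$, $z=z_{i+1}$, $\tau=b_{i+2}$. Then $\ell<z$ and $b_u<z$. If $z<r_v$, then $u$ is inside $v$ and $\ell<G_u$, so $(u,v)$ is a left conflict. Otherwise $b_v<r_v<z$, which forces $\tau=b_v$. Then $v$ is inside $u$ and $z>G_v$, so $(v,u)$ is a right conflict.
\end{proof}

It remains to find a $12$-coloring with no monochromatic left conflict. Write $u\sqsubset v$ if $u$ is inside $v$, $G_u<r_v$, and $r_v$ does not hide $G_u$. This is transitive by Proposition~\ref{prop:between}\ref{i:hide}. It holds for each left conflict $(u,v)$, since $b_u\lhd b_v\lhd r_v$. Write $u\ll v$ if $u\sqsubset v$ and some entry $\ell<G_u$ of $v$ satisfies $\ell\preceq r_u$. We prove three facts, using Proposition~\ref{prop:between}\ref{i:prec} throughout.

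(a) \emph{If $u\sqsubset v\ll w$, then $u\ll w$.} The entry $\ell$ of $w$ with $\ell\preceq r_v$ satisfies $\ell<r_u<r_v$, so $\ell\preceq r_u$.

(b) \emph{If $(u,v)$ is a left conflict and $u\ll w\ll w'$, then $v\sqsubset w'$.} Let $\tau,\ell,z$ witness the conflict, and let $\ell'$ witness $u\ll w$. If $w$ is inside $v$, then $\ell<\ell'<b_u$, and $b_u$ does not hide $\ell'$ as it does not hide $G_u$. So $\ell\preceq\ell'\preceq r_u$, and then $\ell\preceq z\preceq\tau$, which is false. Therefore $v$ is inside $w$ or in the same group. So $v$ is inside $w'$ and $G_v<r_{w'}$. Finally, $r_{w'}$ does not hide $G_v$, since it does not hide $G_u$.

(c) \emph{If $(u_j,u_{j+1})$ is a left conflict for $j=1,\dots,4$, then $u_1\ll u_5$.} Let the witnesses be $\tau_j,\ell_j,z_j$, and write $b_j$ for $b_{u_j}$. If $r_{u_1}<b_4$, then $\ell_4\preceq b_4$ and $b_1\lhd b_4$ give $\ell_4\preceq r_{u_1}$, as required. Otherwise $\tau_3<r_{u_1}<z_2<z_3$. As $b_2\lhd\tau_3$, we get $z_3\preceq z_2\preceq\tau_2$. As $\tau_2\unlhd b_3<z_3$, we then get $z_3\preceq b_3$, a contradiction.

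Let $h(u)$ be the length of a longest $\ll$-chain starting at $u$. By (a) and (b), each left conflict $(u,v)$ satisfies $h(v)\le h(u)\le h(v)+2$. By (c), a path of left conflicts on which $h$ is constant has at most four pairs. Color $u$ by $h(u)\bmod3$ and the length of a longest such path starting at $u$.
\end{proof}

\subsection{Reduction to one face}
We begin the proof of Proposition~\ref{prop:doubles}. By Lemma~\ref{lem:root}, we may assume that a source $x_0$ on the unbounded face reaches every $b$. Let $x_0\le x<b$. Then $x$ lies on the unbounded face of $\up x$, since a directed path from $x_0$ to $x$ meets $\up x$ only in $x$. The digraph $[x,b]$ has one source and one sink. By Euler's formula, its unbounded face is therefore bounded by two directed paths from $x$ to a common vertex $y$, and $F_x(y)=F_x(b)$.

Starting from $x_0$, let $x_{i+1}$ be this vertex $y$ for $[x_i,b]$, and put $F_i(b)=F_{x_i}(b)$. Eventually $F_i(b)=\{b\}$, so levels are defined. An address $\sigma$ of length $j$ determines $x=x_j$. Put $a\preceq_\sigma b$ if $a$ reaches a vertex of $\up x\cap F_x(b)$. The pairs with address $\sigma$ remain pairs, since a path that enters $F_x(b)$ meets $[x,b]$.

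Suppose that $a\in F_x(b)$, $a\not\le b$, and $a\le b'$. Then $b'$ lies in a bounded face of $[x,b]$. A path from $x_0$ to $b'$ meets $[x,b]$, so $x\le b'$ and $F_x(b')\subseteq F_x(b)$. This gives~\ref{N1}. If the level exceeds $i+1$, it also gives $x_{i+1}\le b'$. Then $F_i(b')=F_i(b)$, and~\ref{N2} follows.

So fix an address $\sigma$, and let $U$ be the subgraph induced by $\up x$. If the sink $m^+$ of a double has three edges in $U$, then at most two are needed to preserve $F_x(m^+)$: those on its boundary or, if there are none, one on a path from its vertex $y$ to $m^+$. Delete another one. Now the source $m^-$ of each double can be moved slightly, along an edge of the double that is not in $U$, so that its edges do not cross $U$. Thus each $a$ lies in a face of $U$. Its \emph{entries} are the points at which directed paths from $a$ first arrive in $U$. The relation of Lemma~\ref{lem:faces} is now $\preceq_\sigma$, and we take the faces as groups.

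It remains to bound the dimension of the pairs whose terminals $a$ lie in one face. This face is hidden by none of their terminals $b$. So on these terminals $\preceq_\sigma$ agrees with $\le$, and the deleted edges are not needed for any link. In particular, Theorem~\ref{thm:planar} applies to the pairs whose terminal $b$ has lost an edge, and we discard them. Call a double a \emph{site} if both twins are terminals of the remaining pairs. Discarding two plain sets, we may assume that all terminals belong to sites. Delete the other doubles, all vertices of $U$ that reach no site, and everything in the other faces. Our face becomes part of the unbounded face of $U$.

\subsection{One face}
Let $Q$ be the part of the network outside $U$. Subdivide each edge from $Q$ to $U$ by a new vertex close to $U$, called a \emph{touch}, and regard it as a sink of $Q$. The touches are linearly ordered by the points at which they arrive. Each site has three consecutive touches, on the edges from its source to $U$ and from $Q$ to its sink. After permuting the touches within each site, $Q$ is embedded in a disc with the touches in order on the boundary.

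A \emph{place} is a site or a touch outside the sites. The places are linearly ordered, and we think of each terminal as lying at its site. A witnessing path consists of a \emph{lower part} in $Q$, from $a$ to a touch, and an \emph{upper part} from that touch to $b$. A touch in a site is used only by links that start or end at that site. A path \emph{passes} the places strictly between its ends. We use two facts.
\begin{enumerate}
\item[(X)] Two paths in $Q$ whose ends lie at four alternating places meet.
\item[(O)] If a directed path from a touch $q$ to the sink of a site passes a place, then it meets the tree path to the out-neighbor of each touch there. So $q$ reaches every vertex of $U$ that those touches reach.
\end{enumerate}
Fact (O) is Proposition~\ref{prop:between}\ref{i:meet}. We first treat two special cases.

\begin{lemma}\label{lem:alpha}
Suppose that for each terminal $a$ there is a directed path $P_a$ in $Q$, starting at $a$, that meets the lower part of a witnessing path of $I$ whenever that part passes $a$. Then $\dim(I)$ is bounded.
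\end{lemma}
\begin{proof}
We use induction on $s$. Discarding a plain set, we may assume that the source of each site $m$ that contains a terminal has such a path. Consider a link $a\le b$ with a fixed witnessing path, and let $m$ lie strictly between $a$ and $b$. Either the lower part passes $m$, in which case it meets $P_{m^-}$ and $m^-\le b$, or the upper part passes $m$, in which case it meets the tree path to $m^+$ and $a\le m^+$. By Proposition~\ref{prop:basic}\ref{b:two}, the pairs separated by a gap between consecutive sites have dimension at most $2s+2$. Form blocks with the sites as cells and $\theta=3c_0+4(2s+2)$.

Suppose that links $a\le b$ and $a'\le b'$ cross a block and violate~\ref{L2}. By Proposition~\ref{prop:basic}\ref{b:exchange}, each site of the block is passed by the lower part of one and the upper part of the other. The two touches cut the block into at most three intervals on which these roles are fixed. The pairs inside each interval lie in $N(a,b')$ or in $N(a',b)$. This contradicts the choice of $\theta$.

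The situation of~\ref{L3} does not occur. Indeed, let $q$ and $q'$ be the touches of witnessing paths for $a\le b^*$ and $a'\le b$. As $a\not\le b$ and $a'\not\le b^*$, the places $a,b,q,a',b^*$ appear in this order. If $q'$ is not left of $q$, then $a'\le b^*$ by (O). If $q'$ is between $a$ and $q$, then $a\le b$ by (X). If $q'$ is left of $a$, then the path from $a'$ meets $P_a$, and again $a\le b$. So Lemma~\ref{lem:line} applies.
\end{proof}

Given an interval $J$ of places, call a touch \emph{outer} if it lies outside $J$ and reaches the sink of a site in $J$.

\begin{lemma}\label{lem:beta}
If all terminals lie in $J$ and every $a$ reaches an outer touch, then $\dim(I)$ is bounded.
\end{lemma}
\begin{proof}
We may assume that every $a$ reaches an outer touch to the left of $J$, and in this proof only these are called outer. Also, in this proof inequalities refer to the order of places. Let $\lambda(a)$ be the last site of $J$ whose sink $a$ reaches through an outer touch, and let $P_a$ be a path from $a$ to such a touch $q_a$. By (O), a touch in $J$ before $\lambda(a)$ reaches no sink of $J$ after $\lambda(a)$.

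If $a<a'$, then $\lambda(a)\le\lambda(a')$. This follows from (X) if $q_a<q_{a'}$, and from (O) otherwise. If moreover $\lambda(a)<\lambda(a')$, then $a$ reaches no touch after $a'$, since a path to it would meet $P_{a'}$.

The terminals $a$ that reach no sink of $J$ after $\lambda(a)$ have nested sets of links, so their pairs need one color. Every other $a$ reaches a touch that is not before $\lambda(a)$. Hence for these terminals,
\begin{equation}\label{eq:lambda}
\lambda(a)<\lambda(a')\quad\text{implies}\quad\lambda(a)\le a'.
\end{equation}
Discarding a plain set, we may assume that all terminals lie at their sites. Divide these sites greedily into intervals $W_1,W_2,\dots$ as follows. If $w_i$ is the first site not yet used, then $W_i$ consists of the sites $a\ge w_i$ with $\lambda(a)<w_i$ or $\lambda(a)=\lambda(w_i)$. Thus $\lambda(w_{i+1})\ge w_i$, and $\lambda$ strictly increases from each interval to the next.

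Let $a\in W_i$. It reaches all sinks in $W_1,\dots,W_{i-2}$, so a pair $(a,b)$ has $b$ in $W_{i-1}$ or later. On the other hand, no link from $a$ ends after $W_{i+4}$. For links through outer touches this follows from~\eqref{eq:lambda}. Any other touch reached by $a$ is at most $w_{i+1}<\lambda(w_{i+3})$, so it reaches no sink of $J$ after $\lambda(w_{i+3})\le w_{i+4}$. Therefore the index of the interval containing $a$ increases by at most $5$ in each step of an alternating cycle. After splitting by this index modulo $6$, it is constant on every cycle.

So we may assume that all terminals $a$ lie in one $W_i$, and, up to a plain set, that all terminals $b$ do too. Either $\lambda<w_i$ on $W_i$, or $\lambda$ is constant on $W_i$. In both cases no witnessing path uses an outer touch. In the second case this is because its end would be reached by every $a$, and so would be in no pair. By (X), the paths $P_a$ satisfy the assumption of Lemma~\ref{lem:alpha}.
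\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:doubles}]
It remains to bound $\dim(I)$ in the setting of this subsection.

\smallskip\noindent\emph{Unfolding $Q$.}
Add to $Q$ a source $r$ on the boundary of the disc, between the last and the first touch. Make $Q$ connected by connectors that avoid the touches, and unfold it from $r$. Each $a$ lies in an even layer $Z_i$, and we may assume that $i\bmod4$ is fixed. Group the pairs by $i$ and by the component $C$ of $Q[Z_{\ge i-1}]$ that contains $a$.

The complement of $C$ is connected and contains $r$, so the touches in $C$ are consecutive. The touches reached by the group lie in $C\cap Z_{\le i+1}$. Hence different groups reach disjoint sets of touches that do not interleave. The permutation within a site does no harm: it concerns only the touches of the source of the site, and if that source is a terminal, then all three touches belong to its group. By Lemma~\ref{lem:faces}, we may assume that there is one group.

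Contract the complement of $C$ to $r$, dropping its edges to $U$. Let $P$ be the set of vertices of $Q$ reachable from $r$. Every $a$ reaches $P$. Call the touches in $P$ \emph{top} touches. By (X) and (O),
\begin{enumerate}
\item[(P)] if a top touch $q$ lies strictly between the ends of a link $a\le b$, then $a$ reaches every vertex of $U$ that $q$ reaches.
\end{enumerate}
Up to a plain set, we keep only the sites whose sources belong to the group, and we delete the sinks of the other sites. Consider the pairs whose terminal $b$ has a top touch in its site. By (P), each $a$ reaches an interval of these terminals around its own place, so these pairs have dimension at most $2$. Discard them, delete the sinks of all sites with a top touch, and discard the plain set of pairs whose $a$ lies at such a site. Now no remaining site contains a top touch.

\smallskip\noindent\emph{A second application of Lemma~\ref{lem:nest}.}
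For each $b$ we define intervals $J_i$ and $F_i(b)$ of places, starting with the set $J_0$ of all places. If $b\in J_i$, let $F_i(b)$ be the smallest interval containing all top touches in $J_i$ that reach $b$. Otherwise let $F_i(b)=\emptyset$. Let $J_{i+1}$ be the smallest interval containing all sites in $F_i(b)$ whose sinks are reached by both ends of $F_i(b)$. By (O), both ends reach all sinks in $J_{i+1}$. The intervals $J_i$ shrink until they are empty, so levels are defined. For an address $\sigma$ of length $i$, put $a\preceq_\sigma b$ if $a\le b$ or $a\in F_i(b)$.

Let $(a,b)$ and $b'$ be as in Lemma~\ref{lem:nest}, with $a\in F_i(b)$. By (P), we have $b'\in F_i(b)$. By (O), a top touch outside $F_i(b)$ that reaches $b'$ also reaches $b$, so it is not in $J_i$. This gives~\ref{N1}. If the level exceeds $i+1$, then both $b$ and $b'$ lie in $J_{i+1}$, so $F_i(b')=F_i(b)$. By (P), any $\alpha\notin F_i(b)$ that reaches $b$ also reaches $b'$. This gives~\ref{N2}.

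Fix an address $\sigma$ of length $j$, and let $J=J_j$. There are no links among the pairs with $b\notin J$, since their terminals $b$ lie outside $F_{j-1}(b)$ and their terminals $a$ reach only sinks inside it. On the pairs with $b\in J$ and $a\notin J$, the relation $\preceq_\sigma$ is $\le$, and they form a plain set. So let all terminals lie in $J$. If $a$ reaches an outer top touch, then by (X) it reaches all top touches of $J$ on one side of $a$. On such pairs $\preceq_\sigma$ is again $\le$, and Lemma~\ref{lem:beta} applies. For the remaining pairs, we may delete the edges to $U$ from all top touches outside $J$.

\smallskip\noindent\emph{A last application of Lemma~\ref{lem:faces}.}
By symmetry we may assume that $F_j(b)$ is empty or lies to the left of $a$, for all pairs. Let $U'$ consist of $U$, of $P$, and of a new source $x'$ with edges to $x$ and $r$. This is an embedded digraph with a single source. Choose as unbounded the face at $x'$ that adjoins the right end of the line of places. Then $a\in F_{x'}(b)$ if and only if some top touch to the right of $a$ reaches $b$. Indeed, such a touch gives a closed curve in $[x',b]$ around $a$. If there is none, we can walk from $a$ to the right end without meeting $[x',b]$.

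Define the entries of $a$ with respect to $U'$. The relation of Lemma~\ref{lem:faces} then contains $\preceq_\sigma$, and our pairs remain pairs. On the pairs with $a$ in one face of $U'$ it agrees with $\le$. So we may assume that all terminals $a$ lie in one face. Then they lie in an interval $J'$ that contains no top touch with an edge to $U$. Up to a plain set, all terminals $b$ lie in $J'$ too. By Lemma~\ref{lem:beta}, we may assume that no $a$ reaches a touch that is outer for $J'$. Then the lower parts of all witnessing paths avoid $P$. Let $P_a$ be a directed path from $a$ to $P$. It extends within $P$ to a path from $a$ to $r$, so it meets every lower part that passes $a$. Lemma~\ref{lem:alpha} completes the proof.
\end{proof}

\section{One vortex}\label{sec:vortex}

\subsection{Disc networks}
Consider a network in $\cN(0,1,k)$, so that $D_0$ is drawn in a disc with the vortex outside. Place each vortex vertex $v$ inside the disc, near a point whose bag contains it. Attach two new vertices on the boundary by edges $v^{\rm in}\to v\to v^{\rm out}$. Replace each vortex edge $u\to v$ by $u^{\rm out}\to v^{\rm in}$, and replace $v$ by the two new vertices in all bags. Add a source $r$ on the boundary before the first bag, and make $D_0$ connected by connectors. The relation is unchanged, and the bag size at most doubles.

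We therefore work with \emph{disc networks}, in which all vertices of the vortex are \emph{ports}: non-terminal vertices on the boundary with degree at most one in $D_0$. We write $X_l$ for the bag at a point $l$, and $v_l\in X_l$ for the port at $l$, if there is one. To \emph{close} a port is to delete its vortex edges and remove it from all bags. A disc network has \emph{depth} at most $m$ if $D_0$ is connected, its doubles are padded, and its unfolding from $r$ has no layer after $Z_m$.

\subsection{Bounded depth}
\begin{lemma}\label{lem:depth}
For all $k$ and $m$, the class of disc networks with bags of size at most $k$ and depth at most $m$ is good.
\end{lemma}
\begin{proof}
Let $U$ be the set of vertices reachable from $r$ in $D_0$. We bound the dimension in two situations.
\begin{enumerate}
\item[(A)] The depth is at most $m$. A \emph{cut} is a point whose port lies in $U$.
\item[(B)] The depth is arbitrary, but $U$ contains no port and contains every terminal $b$. A \emph{cut} is a point whose port reaches $U$ in $D_0$.
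\end{enumerate}
The \emph{load} is the largest size of a bag at a cut. We first handle (B) by induction on the load and then on $s$. Then we handle (A) by induction on $m$, the load, and $s$.

Suppose that there are no cuts. In (B), no witnessing path uses a vortex edge, so Proposition~\ref{prop:doubles} applies. In (A), the pairs with $b\in U$ fall under (B). The witnessing paths of the other pairs avoid $U$, as no edge leaves $U$. Those with $a\in U$ need one color. For the rest, contract $U$ to $r$ and reverse all edges, which decreases the depth.

Now let the load be positive. The argument is mostly the same in both situations. Take a spanning tree of $D_0[U]$ directed away from $r$. In (B), extend it by directed paths towards $U$ to all vertices that reach $U$ in $D_0$. For a cut $l$, the tree path $\Gamma_l$ from $r$ to $v_l$ is its \emph{chord}. By padding, chords avoid doubles. The part $F_l=\Gamma_l\cap U$ is a directed path from $r$. In (A) this is the whole chord. In (B) the rest is a directed path $L_l$ from $v_l$. Put $\Sigma_l=\Gamma_l\cup X_l$. In both situations,
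\begin{equation}\label{eq:down}
\text{if $\dn b$ misses $X_l$, then $\dn b\cap\Sigma_l\subseteq F_l$.}
\end{equation}

The chords divide the disc into a sequence of closed sectors. Assign each terminal to a sector that contains it. Every path between terminals assigned to opposite sides of $l$ meets $\Sigma_l$. So the pairs separated by $l$ have dimension at most $2^{k+1}s$, by Proposition~\ref{prop:basic}. A \emph{stretch} $K$ is a union of consecutive sectors. It has at most two \emph{end cuts}, and the cuts between its sectors are \emph{inner}. Let $I_K$ be the set of pairs assigned to $K$.

After a bounded split of $I_K$, we may assume that its witnessing paths avoid the bags at the end cuts. The relation on its terminals is then realized by a network $D_K$, in the same situation, whose cuts are all inner cuts of $K$. To obtain it, close the ports in the end bags and all ports outside $K$. A witnessing path that leaves $K$ returns through the same chord. In (A), it can be rerouted along that chord. In (B), delete everything outside $K$, and for each end cut $l$ add a \emph{shortcut} $u\to w$ for all $u\in L_l$ and $w\in F_l$ with $u\le w$. Omit the shortcuts implied by the other ones and the chord. The remaining ones are nested, so they can be drawn on the outer side of the chord. No path leads from $F_l$ to $L_l$, so the relation is preserved.

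\begin{claim}\label{cl:block}
Let $Y\subseteq I_K$. If the witnessing paths of $Y$ avoid a set that meets the bag of every inner cut of $K$, then $\dim(Y)$ is bounded.
\end{claim}
\begin{proof}
Closing the ports of this set in $D_K$ decreases the load.
\end{proof}

\begin{claim}\label{cl:cover}
If a link from $a$ has its ends on opposite sides of $K$, then the set $Y=\{(\alpha,\beta)\in I_K:a\not\le\beta\}$ has bounded dimension.
\end{claim}
\begin{proof}
The witnessing paths of $Y$ avoid $\up a$. In (A), the set $\up a$ meets every $\Sigma_l$ in $K$, and hence every $X_l$. So Claim~\ref{cl:block} applies.

In (B), take a minimal subpath $W$ of the witnessing path that joins the sets $\Sigma_l$ of the two end cuts. Call its maximal subpaths in $D_0$ \emph{arches}. An arch ends at ports or on the end chords, and it separates a region \emph{under} it from $r$ within $K$. If $W$ misses the bag of an inner cut $l$, then $v_l$ lies under an arch. Every vertex of $U$ under an arch lies in $\up a$, since its tree path meets the arch.

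Delete $\up a$ from $D_K$. We remain in situation (B). A port under an arch that joins two ports no longer reaches $U$ within the disc. At most two arches have an end on an end chord. Let $Z$ be the union of the regions under them. We may assume that the witnessing paths of $Y$ also avoid the bags at the ports where these arches end. Then these paths cannot enter $Z$, and they leave it only through shortcuts. No terminal $\beta$ lies in $Z$. So the witnessing paths of the pairs with $\alpha\in Z$ meet the paths $L_l$ of the end cuts, and Proposition~\ref{prop:basic}\ref{b:two} applies. For the other pairs, delete $Z$ too. Now the bag of every remaining cut has lost a vertex of $W$, so the load has decreased.
\end{proof}

Let $c_1$ be a bound for both claims. A single sector has no inner cut, so Claim~\ref{cl:block} applies to it. Form blocks with the sectors as cells and $\theta=3c_1+2c_0$. Then the following holds.
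\begin{enumerate}
\item[(K)] If a link from $a$ crosses a block and $\dn b$ meets the bags of all its inner cuts, then $a\le b$.
\end{enumerate}
Indeed, otherwise the pairs $(\alpha,\beta)$ of the block are covered by those with $\alpha\not\le b$, those with $a\not\le\beta$, and $N(a,b)$.

We verify~\ref{L2}. Let $a\le b$ and $a'\le b'$ cross a block, with $a\not\le b'$ and $a'\not\le b$. At an inner cut $l$, their witnessing paths do not both meet $F_l$. So $\dn b\cup\dn b'$ meets $X_l$ by~\eqref{eq:down}. Apply Claim~\ref{cl:block} to this set, and Claim~\ref{cl:cover} to $a$ and to $a'$. Apart from three sets of dimension at most $c_1$, the pairs of the block lie in $N(a,b')\cup N(a',b)$. This contradicts the choice of $\theta$.

We verify~\ref{L3}. Let $W$ be a witnessing path for $a\le b^*$, and consider the terminals $\alpha\not\le b^*$ with $\pi(\alpha)<j-3$. If $\dn b^*$ meets the bags of all inner cuts of block $j-3$, then $B_{j+3}(\alpha)=\emptyset$ by (K). Next suppose that we are in (A) and that $W$ contains $v_l$ for a cut $l$ of one of the blocks $j-3,\dots,j+3$. Then $F_l\subseteq\dn b^*$, so $\up\alpha$ misses $F_l$. Hence $B_{j+3}(\alpha)$ is determined by $\up\alpha\cap X_l$, and there are at most $2^k$ such sets.

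We show that one of these two cases occurs. Otherwise, by~\eqref{eq:down}, there is an inner cut $l_0$ of block $j-3$ such that $W$ meets $\Sigma_{l_0}$ only in $F_{l_0}$. After its last vertex there, $W$ stays in $D_0[U]$ until it has crossed block $j+2$, since it can leave $U$ only at the port of a cut. As $a\not\le b$, by (K) there are inner cuts $l$ of block $j-2$ and $l'$ of block $j+2$ whose bags miss $\dn b$. A subpath of $W$ from $F_l$ to $F_{l'}$, together with initial segments of $F_l$ and $F_{l'}$, bounds a closed region $\Omega$, which may be degenerate. This region contains no port, and its boundary lies in $\dn b^*$.

Some witnessing path to $b$ crosses block $j-2$. By~\eqref{eq:down}, its last vertex in $\Sigma_l\cup\Sigma_{l'}$ lies on $F_l$ or $F_{l'}$, and there it precedes $W$, because $a\not\le b$. The rest of the path avoids $W$, so $b\in\Omega$. Now $\up a'$ is connected, contains $b$, and misses $\dn b^*$. So it lies in the interior of $\Omega$. But a link from $a'$ crosses block $j+3$, a contradiction. Thus Lemma~\ref{lem:line} applies.
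\end{proof}

\subsection{Arbitrary depth}
\begin{proposition}\label{prop:vortex}
For every $k$, the class $\cN(0,1,k)$ is good.
\end{proposition}
\begin{proof}
Take a disc network with $D_0$ connected, and unfold $D_0$ from $r$. For $i\ge1$, a \emph{piece of level $i$} is a component $C$ of $D_0[Z_{\ge i}]$. Its complement is connected and contains $r$, so its ports are consecutive. Let $J_C$ be the boundary arc from its first to its last port, and let $S_C$ be the union of the bags at the ends of $J_C$. Both are empty if $C$ has no port. A vortex edge with exactly one end in $C$ has an end in $S_C$. The directions of the edges between layers now give the following.
\begin{enumerate}
\item[(S)] A directed path that leaves a piece $C$ of odd level, or enters a piece $C$ of even level, meets $S_C$.
\end{enumerate}

We may assume that, for some $\rho\in\{1,3\}$, no terminal $b$ lies in a layer $Z_i$ with $i\equiv\rho\pmod4$. The pieces of these levels, with $D_0$ as the root, form a tree under inclusion. Place each terminal at the smallest node that contains it. By (S), condition~\ref{T1} holds with the classes given by $\up a\cap S_y$. Condition~\ref{T2} is vacuous for the children of the root. Otherwise it holds with the classes given by $\dn b\cap S_z$, where $z$ is a piece of even level between $y$ and its parent. By Lemma~\ref{lem:tree}, it remains to bound the weight of a node $x$. Let its children have level $i$.

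If $x$ is not the root, we may assume that witnessing paths avoid $S_x$. Then they stay in $x$, so we close the ports outside $x$ and contract the complement of $x$ to $r$. Next we remove the deep layers. For each piece $w$ of level $i+2$, delete its vertices in the layers after $Z_{i+2}$, except those in $S_w$. Add an edge $u\to v$ whenever $u<v$, $v\in S_w$, and $u$ is in $S_w$ or is a remaining port of $w$. A path that enters $w$ by an edge of $D_0$ stays in $Z_{i+2}$ until it reaches a port. Every other way into or out of $w$ meets $S_w$. So reachability is preserved among the vertices outside these pieces and the vertices of the sets $S_w$. These include all vertices of the sets $S_C$ for pieces $C$ of level $i$ or $i+1$.

Replace each terminal $a$ in a child $y$ by a new source with edges to $\up a\cap S_y$. Each terminal $b$ in $y$ lies in a piece $z$ of level $i+1$. Replace it by a new sink with edges from $\dn b\cap S_z$. Identify the new sources, and the new sinks, that have the same child and the same neighbors. By (S), the links between terminals that do not lie in a common child are unchanged, and no link is created. If we add all edges from the new sources to the new sinks of each child, we obtain $R_{\{x\}}^+$. Without these edges, and after a bounded split that leaves one new source in each child, we obtain a relation $R'$ as in Proposition~\ref{prop:se}. So $\se$ is bounded in both cases.

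All new edges can be put into the vortex. Add $S_w$ to the bags along $J_w$, each new source to the bags along $J_y$, and each new sink to the bags along $J_z$, or along $J_y$ if it has no neighbor in $S_z$. A child without ports gives at most two new vertices, which we draw in the disc. The arcs of one level are disjoint, so the bags still have bounded size. Only a bounded number of layers remain, so the corresponding disc network has bounded depth. Lemma~\ref{lem:depth} bounds the weight of $x$.
\end{proof}

\section{Surfaces}\label{sec:surfaces}

We use the following consequence of the tree-cotree decomposition; see~\cite{Eppstein} and the proof of~\cite[Theorem~12]{DMW}. If a graph of Euler genus $g$ has a rooted spanning tree, then it has a tree decomposition in which every bag is covered by $2g+3$ tree paths ending at the root.

\begin{lemma}\label{lem:paths}
Let $I$ be a set of pairs in a network from $\cN(g,h,k)$. There is $I'\subseteq I$ with $\dim(I)\le4\dim(I')+8$ whose relation is realized by a network with a tree decomposition in which each bag is covered by a bounded number of directed paths.
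\end{lemma}
\begin{proof}
Split $I$ according to whether $b$ is reachable from a vortex, and keep the part of larger dimension. If no $b$ is, delete the vortices, apply Lemma~\ref{lem:root}, and regard the new source as a vortex with one vertex. In either case, let $U$ be the set of vertices reachable in $D_0$ from the vertices shared with vortices. Every vertex of $D_0$ on a witnessing path reaches $U$ in $D_0$, so we delete the vertices that do not. Then $D_0$ has a spanning forest, rooted at the shared vertices, in which each path to a root is a union of two directed paths. By padding, the doubles can be taken as leaves.

In each vortex disc, draw a cycle with one vertex for each bag, and join each shared vertex to the vertex of its own bag. Add a center adjacent to the whole cycle. Join the centers by a tree, at the cost of at most $h$ handles. Extend the forest to a spanning tree that uses no edges of these cycles, and take the tree decomposition above. Delete the centers, replace each cycle vertex by its bag, and replace each double by both twins. This is a tree decomposition of the network, as required.
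\end{proof}

\begin{lemma}\label{lem:pure}
Suppose that a network has a tree decomposition in which each bag is covered by $\kappa$ directed paths. Let $Y_1,Y_2$ be sets of pairs of dimension at least $d$. Then there are $Y_i'\subseteq Y_i$ of dimension at least $d/(3\cdot2^\kappa)$ such that either all or none of the possible links from terminals of $Y_1'$ to terminals of $Y_2'$ are present.
\end{lemma}
\begin{proof}
Assign each terminal to a node whose bag contains it. For a set $X$ of nodes, let $\mu(X)$ be the dimension of the pairs of $Y_1$ whose terminal $a$ is assigned to $X$. This function is subadditive. We first find subsets of dimension at least $d/3$ such that all directed paths from terminals of the first to terminals of the second meet one bag.

If a single node has $\mu\ge d/3$, this is immediate. Otherwise we partition the nodes into two sets with $\mu\ge d/3$ that are separated by one bag. Either an edge of the tree gives such a partition, or there is a node all of whose complementary components have $\mu<d/3$, and we group these components greedily. One of the two sets contains the terminals $b$ of a subset of $Y_2$ of dimension at least $d/2$. We use the other set for $Y_1$.

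Now consider in turn the $\kappa$ paths that cover the bag. For such a path, let $f(a)$ be the index of its first vertex in $\up a$, and $g(b)$ the index of its last vertex in $\dn b$, with values $+\infty$ and $-\infty$ if there is none. There is a link through the path exactly when $f(a)\le g(b)$. Let $\theta$ be least such that the pairs of the first set with $f(a)\le\theta$ have at least half its dimension. Then so do those with $f(a)\ge\theta$. In the second set, the pairs with $g(b)\ge\theta$ or those with $g(b)<\theta$ have at least half the dimension. Choosing accordingly, we make all or none of the links through this path present.
\end{proof}

\begin{proposition}\label{prop:surface}
For all $g,h,k$, the class $\cN(g,h,k)$ is good.
\end{proposition}
\begin{proof}
We use induction on $g$, then on $h$, then on $s$. The case $g=0$, $h\le1$ is Proposition~\ref{prop:vortex}. Otherwise suppose that $\dim(I)$ is very large. By Lemma~\ref{lem:paths} and two applications of Lemma~\ref{lem:pure}, there are $Y_1,Y_2\subseteq I$, still of very large dimension, such that in each direction all or none of the links between them are present. By~\eqref{eq:N}, they are not all present in both directions. Let $H_i$ be the union of the witnessing paths of $Y_i$ in the original network. A common vertex would give links in both directions, so $H_1$ and $H_2$ are disjoint. Pairs of $Y_i$ with a terminal outside $H_i$ lie on no cycle and can be ignored.

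Put a \emph{center} in each vortex disc. Let $H_i^*$ consist of the drawing of $H_i\cap D_0$, the centers, and an edge from each center to each vertex of $H_i$ on the boundary of its disc. A path or cycle in $H_1^*$ gives a curve that meets $H_2^*$ only in centers. Indeed, if it passes through a double used by $H_2$, then $H_2$ uses only the third edge there, and the curve can be pushed off. We also note that, by Proposition~\ref{prop:basic}\ref{b:avoid}, we may delete a bounded number of bags. This cuts the vortices into disjoint segments, and any concatenation of these is again a path decomposition.

Suppose that the surface is not the sphere. Either $H_1^*$ contains a nonseparating cycle, or some nonseparating simple closed curve is disjoint from $H_1^*$. So for some $i$, there is a nonseparating simple closed curve that meets $H_i^*$ only in centers. Cut along it and cap the holes. This reduces the genus and splits each vortex into at most two. Thus, after a bounded split, $Y_i$ is realized in $\cN(g-1,2h,k)$, a contradiction.

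On the sphere, suppose that $H_1^*$ contains a path between two centers, and take one with no other center on it. Merging the two discs along this curve realizes $Y_2$, after a bounded split, in $\cN(0,h-1,k)$. If there is no such path, then each component of $H_1$ meets at most one vortex. Then Propositions~\ref{prop:basic}\ref{b:parts} and~\ref{prop:vortex} bound $\dim(Y_1)$. Both cases are contradictions.
\end{proof}

\section{Proof of the main result}

We use the structure theorem in the following form. The \emph{torso} of a bag is obtained by making its intersection with each neighboring bag a clique.

\begin{theorem}[{\cite{RS}; \cite[Theorem~4]{DKMW}}]\label{thm:structure}
For every $t$ there is $k$ such that every graph with no $K_t$ minor has a rooted tree decomposition $(V_x)$, with sets $Z_x\subseteq V_x$ of size at most $k$, such that for each node $x$:
\begin{enumerate}
\item the torso of $V_x$ minus $Z_x$ is the union of a graph $G_x$ embedded in a surface of Euler genus at most $k$ and at most $k$ vortices with bags of size at most $k$;
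\item for each child $y$ of $x$, we have $V_x\cap V_y\subseteq Z_y$, and $(V_x\cap V_y)\setminus Z_x$ is contained in a set $X_y$ that is a bag of a vortex, or a vertex, an edge, or a facial triangle of $G_x$.
\end{enumerate}
\end{theorem}

In~\cite{DKMW} a vortex has one bag for each vertex that it shares with $G_x$. So the vortices with at most three shared vertices can be moved into $Z_x$, and we may assume that the facial triangles contain no vortex discs.

\begin{theorem}\label{thm:technical}
For every $t$, the class of networks whose underlying graphs have no $K_t$ minor is good.
\end{theorem}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:structure}. For each node $x$ and each set $X$ that occurs as $X_y$, insert a new child of $x$ with bag $X\cup Z_x$, and make it the parent of all children $y$ with $X_y=X$. Place each terminal at the highest node whose bag contains it. Adjacent bags have bounded intersections, so~\ref{T1} and~\ref{T2} hold. By Lemma~\ref{lem:tree}, it suffices to bound the weights.

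At an inserted node, we may assume that witnessing paths avoid its bag. Then no link joins different branches, and Proposition~\ref{prop:basic}\ref{b:parts} applies.

At an original node $x$, we may assume that witnessing paths avoid $Z_x$. Then they stay in the subtree of $x$, and they enter and leave each branch through its set $X$. After a further bounded split, all terminals $a$ in one branch have the same set $\up a\cap X$, and all terminals $b$ in it have the same set $\dn b\cap X$. Take the digraph induced by $V_x\setminus Z_x$. For each branch, add the edges $u\to v$ for all $u<v$ in $X$. Replace the terminals of the branch by one source with edges to $\up a\cap X$ and one sink with edges from $\dn b\cap X$. This realizes a relation $R'$ as in Proposition~\ref{prop:se}. Adding an edge from the source to the sink of each branch realizes $R_{\{x\}}^+$. In both cases $\se$ is bounded.

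If $X$ is a bag of a vortex, add the two new vertices to that bag. Suppose that $X$ is a facial triangle and both new vertices are adjacent to all of $X$. Then the edge between them is redundant, and we draw them as a double in the face. In all other cases they can be embedded in the face, or beside the vertex or edge $X$. So both networks belong to $\cN(k,k,k+2)$, and Proposition~\ref{prop:surface} bounds the weight of $x$.
\end{proof}

Theorem~\ref{thm:main} is the case $Q=P$ of the following statement.

\begin{corollary}\label{cor:sub}
For every $t$ there is a function $f_t$ such that $\dim(Q)\le f_t(\se(Q))$ whenever $Q$ is a subposet of a poset $P$ whose cover graph has no $K_t$ minor.
\end{corollary}
\begin{proof}
We may assume that $t\ge5$ and that $Q$ is not a chain. Direct the cover graph of $P$ upwards. For each $q\in Q$, attach a new source $q^-$ and a new sink $q^+$ by edges $q^-\to q\to q^+$. This network has no $K_t$ minor. Let $I$ consist of the pairs $(p^-,q^+)$ with $p$ and $q$ incomparable in $Q$. Then $\dim(I)=\dim(Q)$.

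Suppose that $n\ge3$ and that elements $a_1,\dots,a_n,b_1,\dots,b_n$ of $Q$ satisfy $a_i\le b_j$ exactly when $i\ne j$. The elements $a_i$ are pairwise incomparable, and so are the elements $b_j$. Moreover, $b_j\le a_i$ would give $a_l\le b_l$ for any $l\notin\{i,j\}$. So these elements induce $S_n$. Hence $\se(I)\le\max(2,\se(Q))$, and Theorem~\ref{thm:technical} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{PD1} H.~S. Blake, J.~Hodor, P.~Micek, M.~T. Seweryn, and W.~T. Trotter. Planarity and dimension I. arXiv:2510.18603, 2025.
\bibitem{PD2} H.~S. Blake, J.~Hodor, P.~Micek, M.~T. Seweryn, and W.~T. Trotter. Planarity and dimension II. arXiv:2607.09294, 2026.
\bibitem{BMT} H.~S. Blake, P.~Micek, and W.~T. Trotter. Boolean dimension and dim-boundedness: Planar cover graph with a zero. arXiv:2206.06942, 2022.
\bibitem{Colcombet} T.~Colcombet. A combinatorial theorem for trees. In \emph{Proc. ICALP}, 2007.
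\bibitem{DKMW} R.~Diestel, K.~Kawarabayashi, T.~M\"uller, and P.~Wollan. On the excluded minor structure theorem for graphs of large treewidth. \emph{J. Combin. Theory Ser. B} 102, 2012. arXiv:0910.0946.
\bibitem{DMW} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood. Layered separators in minor-closed graph classes with applications. \emph{J. Combin. Theory Ser. B} 127, 2017. arXiv:1306.1595.
\bibitem{DM} B.~Dushnik and E.~W. Miller. Partially ordered sets. \emph{Amer. J. Math.} 63, 1941.
\bibitem{Eppstein} D.~Eppstein. Dynamic generators of topologically embedded graphs. In \emph{Proc. SODA}, 2003.
\bibitem{FMM} S.~Felsner, T.~M\'esz\'aros, and P.~Micek. Boolean dimension and tree-width. \emph{Combinatorica} 40, 2020.
\bibitem{HMT} J.~Hodor, P.~Micek, and W.~T. Trotter. On dimension of posets excluding a standard example. arXiv:2610.24774, 2026.
\bibitem{JMPW} G.~Joret, P.~Micek, M.~Pilipczuk, and B.~Walczak. Cliquewidth and dimension. In \emph{Proc. SODA}, 2024. arXiv:2308.11950.
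\bibitem{Kelly} D.~Kelly. On the dimension of partially ordered sets. \emph{Discrete Math.} 35, 1981.
\bibitem{McG} S.~McGuinness. On bounding the chromatic number of L-graphs. \emph{Discrete Math.} 154, 1996.
\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B} 89, 2003.
\bibitem{ST} N.~Streib and W.~T. Trotter. Dimension and height for posets with planar cover graphs. \emph{European J. Combin.} 35, 2014.
\bibitem{Thorup} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM} 51, 2004.
\bibitem{TM} W.~T. Trotter and J.~I. Moore. The dimension of planar posets. \emph{J. Combin. Theory Ser. B} 22, 1977.
\bibitem{Walczak} B.~Walczak. Minors and dimension. \emph{J. Combin. Theory Ser. B} 122, 2017.
\end{thebibliography}

\end{document}
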